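\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{uw}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{On the spectral rigidity of smooth flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
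\maketitle

\begin{abstract}
We prove that the spectrum of a typical minimal area-preserving flow with simple saddles determines the genus of the surface and the periods of the flow, although the flow has no non-zero eigenvalues. More precisely, there is a set of full measure of such flows, in every genus, any two of which are spectrally disjoint unless a diffeomorphism identifies their cohomology classes. For special flows over almost every rotation under a roof with one symmetric logarithmic singularity we obtain a complete classification of Halmos--von Neumann type: two such flows are either spectrally disjoint or isomorphic up to time reversal.
\end{abstract}

\footnotesize
\tableofcontents
\normalsize

\section{Introduction}
Let $\cT=(T_t)_{t\in\R}$ be an ergodic flow on a probability space, $(U_t)_{t\in\R}$ its Koopman representation and $\sigma_\cT$ its reduced maximal spectral type. How much of $\cT$ can be read from $\sigma_\cT$? For discrete spectrum the whole flow can, by the Halmos--von Neumann theorem~\cite{HvN}. The model case is a linear flow on the torus. It is given by a closed $1$-form $\eta$, and its eigenvalues are, up to the factor $2\pi$, the elements of the \emph{group of periods}
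$$
\Lambda=\Big\{\int_\gamma\eta:\ \gamma\text{ a closed curve}\Big\}.
$$
Every smooth flow preserving an area form of total mass one on a closed orientable surface is given by a closed $1$-form, so it has a group of periods as well. In genus $g\ge2$, however, a typical minimal flow with simple saddles is weakly mixing~\cite{U1}. It is then not clear that $\sigma_\cT$ remembers $\Lambda$, or even $g$.

What is known about $\sigma_\cT$ comes largely from limits of the form
\begin{equation}\label{eq:limit}
U_{t_n}\to\int_\R U_s\,dP(s)
\end{equation}
in the weak operator topology. Fr\k{a}czek and Lema\'nczyk~\cite{FL03,FL04} used them to prove singularity of the spectrum for special flows over rotations under a symmetric logarithm. These represent Blokhin's smooth flows. Ku\l{}aga-Przymus~\cite{KP}, following Lema\'nczyk and Parreau, computed $P$ for very well approximable rotations and deduced that the third symmetric tensor power associated with $\sigma_\cT$ has simple spectrum. Berk and Kanigowski~\cite{BK} showed that, over almost every rotation, distinct positive integer rescalings of such a flow are spectrally disjoint. For other roofs over rotations see~\cite{KS,Sh}.

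In higher genus, after a special case in~\cite{CFKU}, Fr\k{a}czek, Kanigowski and Ulcigrai~\cite{FKU} proved that a typical minimal flow with simple saddles has singular spectrum and that \emph{almost every pair} of such flows is spectrally disjoint (compare~\cite{Ch} for interval exchanges). This does not say which pairs are exceptional. In particular it says nothing about a flow and its rescalings. Berk and Ulcigrai~\cite{BU} proved Furstenberg disjointness of rational rescalings and asked about spectral disjointness.

We prove the following.
\begin{itemize}
\item[(A)] In each genus $g\geq2$ there is a set of full measure of minimal flows with simple saddles with this property. If \emph{any} two flows from these sets are not spectrally disjoint, then a diffeomorphism between the surfaces identifies the cohomology classes of their $1$-forms. So they have the same genus and the same group of periods (Theorem~\ref{tw:main}, Corollary~\ref{wn:smooth}).
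\item[(B)] Special flows over almost every rotation under a roof with one symmetric logarithmic singularity are classified by $\Lambda$ and two real numbers. If these agree, the flows are isomorphic up to time reversal. Otherwise they are spectrally disjoint (Theorem~\ref{tw:torus}).
\end{itemize}
Thus every non-zero piece of $\sigma_\cT$ determines $g$ and $\Lambda$. The condition of full measure concerns only the relative periods, and the area form is arbitrary. Statement (A) implies the two results of~\cite{FKU} quoted above and the spectral disjointness of all real rescalings of different absolute values. For $g\ge2$ we do not obtain a complete classification, since we do not compare flows with the same cohomology class.

The limits~\eqref{eq:limit} say that $\hat\sigma(t)$ is large near the period of an almost closed orbit filling most of the surface. Our main work is a converse. Whenever $\hat\sigma(t)$ is large, $t$ is abnormally close to the period of some almost closed orbit. If two flows share a piece of spectrum, their almost closed orbits therefore correspond to each other, and this correspondence turns out to be linear on homology.

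Several ingredients come from earlier work. Cancellations in Birkhoff sums of the derivative of the roof are due to Ulcigrai~\cite{U2}. The idea of combining them with rigidity through a local product structure is from~\cite{FKU}. Large cylinders are used in~\cite{CFKU}, and surfaces close to a torus in~\cite{BU}. Our use of shearing follows a principle of Ratner~\cite{Ra}. We prove the versions that we need.

\section{Definitions}

\subsection{Spectral theory}
We write $U_tG=G\circ T_t$ and $\hat\sigma(t)=\int e^{it\lambda}\,d\sigma(\lambda)$. Every finite measure $\sigma\ll\sigma_\cT$ satisfies $\hat\sigma(t)=\langle U_tG,G\rangle$ for some $G$ in the space $L^2_0$ of zero mean functions. Two flows are \emph{spectrally disjoint} if their reduced maximal spectral types are mutually singular. For a finite measure $Q$ on $\R$ put $U_QG=\int U_sG\,dQ(s)$. We also put $\cA_wG=\frac1w\int_0^wU_sG\,ds$ and $G'=\frac{d}{ds}U_sG|_{s=0}$.

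\subsection{Translation surfaces}
For $g\ge2$ let $\cH_g$ be the space of translation surfaces of area one and genus $g$ with $2g-2$ simple zeros. Let $\cH_1$ be the space of flat tori of area one with a marked point, which we also call a zero. These spaces are connected and carry the Masur--Veech probability measure. The Teichm\"uller flow is written $X_q=\operatorname{diag}(q,q^{-1})X$, $q>0$.

For $\gamma\in H_1(X,\R)$ put $u(\gamma)=\int_\gamma dx$ and $v(\gamma)=\int_\gamma dy$. Let $\|\gamma\|_q$ be the infimum of the lengths in $X_q$ of real cycles representing $\gamma$, and let $|\gamma|=\|\gamma\|_1$. Then
$$
q|u(\gamma)|\le\|\gamma\|_q,\qquad |v(\gamma)|\le|\gamma|,\qquad \|\gamma\|_{q'}\le\max(q/q',q'/q)\|\gamma\|_q.
$$
The \emph{asymptotic cycle} $\xi=\xi_X$ of the vertical flow is Poincar\'e dual to $[dx]$ and satisfies $v(\xi)=1$. We choose the sign of the intersection form so that $\langle\xi,\gamma\rangle=u(\gamma)$. The group $\Lambda(X)=u(H_1(X,\Z))$ is generated by the coordinates of $\xi$ in any integer basis.

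A subset of $[1,\infty)$ is \emph{log-dense} if it contains an element of size $q^{1+o(1)}$ as $q\to\infty$.

\subsection{Special flows}
Suppose that $X$ has no vertical saddle connection. A \emph{section} is a smooth simple closed curve $I$ which avoids the zeros and is transverse to the vertical direction. Parametrized by $x$, it is a circle of length $|I|$. Let $T$ be the vertical return map to $I$, and let $\Sigma\subset I$ be the finite set of points which hit a zero before returning. Then $T$ is a translation on each component of $I\setminus\Sigma$. Birkhoff sums are denoted by $f^{(k)}$, $k\in\Z$.

\begin{df}
A \emph{logarithmic flow over $X$} is the special flow over such a map $T$ under a roof $f\in C^2(I\setminus\Sigma)$ such that $\inf f>0$, $\int_If\,dx=1$ and, near each $\beta\in\Sigma$,
\begin{equation}\label{eq:roof}
f''(x)=C_\beta(x-\beta)^{-2}+O(|x-\beta|^{-1}),\qquad C_\beta>0.
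\end{equation}
\end{df}
The flow acts on $I^f=\{(x,s):0\le s<f(x)\}$ and preserves the probability measure $d\mu=dx\,ds$. The mean of $f$ is $\bar f=1/|I|$. We ignore the finitely many orbits which meet a singularity. For $p=(x,s)$ and small $d$ put
$$
p+d=T_s(x+d,0).
$$
Outside a set whose measure tends to $0$ with $d$, this is $(x+d,s)$. There the map $p\mapsto p+d$ is injective and preserves $\mu$.

\subsection{Towers}
A number $\kappa\in(0,1/2)$ is fixed in Proposition~\ref{pr:AF} below. For an arc $S\subset I$ put
$$
D_k(x,S)=\big|\#\{0\le i<k:T^ix\in S\}-k|S|/|I|\big|.
$$
An integer $h$ is \emph{$B$-balanced} if $D_k(x,S)\le B(1+h|S|)^{1-\kappa}$ for all $x$, all $S$ and all $k\le h$.

A \emph{tower} of height $h$ consists of pairwise disjoint open arcs $J,TJ,\dots,T^{h-1}J$ which miss $\Sigma$ and satisfy $T^hx=x+\tau|J|$ on $J$, where $0<\tau<1$. We call $\tau$ the \emph{twist} and $1-h|J|/|I|$ the \emph{defect}. The \emph{class} of the tower is the homology class of the vertical segment from $x\in J$ to $T^hx$, closed by the short arc of $I$. The \emph{coordinate} $z\in(0,1)$ of a point $x$ of the tower, or of a point $(x,s)$ above it, is the relative position of $x$ in its level. We put $\varphi(z)=f^{(h)}(x)$, where $x\in J$ has coordinate $z$.

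A \emph{double tower} consists of two towers $(J,h,\tau)$, $(J',h',\tau')$ and an integer $m\geq2$ such that $mh\le h'$ and $T^{jh}J'\subset J$ for $0\le j<m$. Its \emph{height} is $h$ and its \emph{defect} is $1-mh|J'|/|I|$. This number bounds the defects of both towers. All defects will be at most $1/2$. Since the arcs $J'+j\tau|J|$, $0\le j<m$, are disjoint and lie in $J$,
\begin{equation}\label{eq:sizes}
|J'|\le\tau|J|,\qquad \frac1{2\tau}\le m\le\frac2\tau,\qquad h'\le\frac{4h}\tau.
\end{equation}
In particular, if $h$ is $B$-balanced then $h'$ is $(5B/\tau)$-balanced.

\section{Tools}
We use three known results.

\begin{pr}[\cite{Ma,Ve}]\label{pr:MV}
The Teichm\"uller flow is mixing on $\cH_g$. It is ergodic on every connected finite cover of $\cH_g$.\footnote{The Hopf argument for ergodicity is local, so it applies to connected finite covers without change.}
\end{pr}

\begin{pr}[\cite{AF}; classical for $g=1$]\label{pr:AF}
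There is $\kappa=\kappa(g)\in(0,1/2)$ such that for almost every $X\in\cH_g$ and some $C=C(X)$,
$$
\Big|\int_\gamma\phi\,dy-s\int_X\phi\Big|\le C\|\phi\|_{C^1}s^{1-2\kappa}
$$
for all $C^1$ functions $\phi$ supported away from the zeros and all upward vertical segments $\gamma$ of length $s\ge1$ containing no zero.
\end{pr}

\begin{pr}[\cite{FL04}]\label{pr:FL}
Consider the special flow over an irrational rotation by $\alpha$ under $f\in L^2$ with $\inf f>0$ and mean $\bar f$. Suppose that $h_n\to\infty$, $\|h_n\alpha\|\to0$, and that $f^{(h_n)}-h_n\bar f$ is bounded in $L^2$ and converges in distribution to $P$. Then $U_{h_n\bar f}\to\int U_{-s}\,dP(s)$ weakly.
\end{pr}

We now describe our set of full measure.

\begin{df}
A surface $X\in\cH_g$ without vertical saddle connections is \emph{regular} if the following conditions hold for every section.
\begin{itemize}
\item[(R1)] $D_k(x,S)=O(k^{1-\kappa})$ uniformly in $x$ and $S$.
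\item[(R2)] As $q\to\infty$, the norm $\|\cdot\|_q$ agrees up to a factor $q^{o(1)}$ with the supremum norm in some symplectic basis of $H_1(X,\Z)$. Moreover, $|v(\gamma)|\ge q^{1-o(1)}\|\gamma\|_q^{-2g-1}$ uniformly over non-zero integer classes $\gamma$.
\item[(R3)] For each $\delta>0$ there is $B$ with the following property. There are arbitrarily small $\tau_0$, and for each of them arbitrarily small $\tau_0'$, such that the $B$-balanced heights of double towers with defect less than $\delta$, $\tau\in[\tau_0,2\tau_0]$ and $\tau'\in[\tau'_0,2\tau'_0]$ form a log-dense set.
\item[(R4)] There is $B$ such that for all $\delta,\nu>0$ and all large $q$, the group $H_1(X,\Z)$ is generated by the classes of towers with $B$-balanced height in $[q,q^{1+\nu}]$ and with defect and twist less than $\delta$.
\item[(R5)] $\xi$ is not an eigenvector of any non-scalar rational matrix.
\end{itemize}
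\end{df}
Regularity is preserved by the Teichm\"uller flow. By (R1), logarithmic flows over regular surfaces are ergodic.

\begin{pr}\label{pr:regular}
Almost every $X\in\cH_g$ is regular.
\end{pr}
\begin{proof}
If $\mathcal B\subset\cH_g$ has positive measure, the ergodic theorem shows that for almost every $X$ the numbers $q=e^n$ with $X_q\in\mathcal B$ form a log-dense set. We will use this for countably many sets $\mathcal B$. Condition (R5) excludes only countably many proper subspaces.

\emph{Condition (R1).} Enclose the indicator of $S$ between two smooth functions which differ from it on a set of length $O(\vep)$. Multiply them by a fixed bump function along the verticals in a collar of $I$. By Proposition~\ref{pr:AF}, a vertical segment of length $s$ crosses $S$ exactly $s|S|+O(\vep s+\vep^{-1}s^{1-2\kappa})$ times. Take $\vep=s^{-\kappa}$ and compare with the case $S=I$.

\emph{Condition (R2).} Let $\mathcal B$ be a compact set of positive measure in one period chart. On $\mathcal B$ the norm $|\cdot|$ is comparable to the supremum norm in a fixed symplectic basis. For a non-zero integer class $\gamma$, the subset of $\mathcal B$ on which $|v(\gamma)|<\vep$ has measure $O(\vep)$. So the subset on which $|v(\gamma)|<n^{-2}|\gamma|^{-2g-1}$ for some such $\gamma$ has measure $O(n^{-2})$. By the Borel--Cantelli lemma, almost surely $X_{e^n}$ avoids it for all large $n$. For a given $q$ use $e^n=q^{1+o(1)}$ with $X_{e^n}\in\mathcal B$.

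\emph{Balanced heights.} Call $Z\in\cH_g$ \emph{$B$-even} if a vertical segment of length $b\le2$ and a horizontal segment of length $s$, both free of zeros, always meet $bs$ times up to an error $B(1+s)^{1-\kappa}$. Suppose that $X_q$ is $B$-even, $q$ is large and $\frac12q|I|\le h\le\frac32q|I|$. By (R1), a vertical segment in $X$ with $k\le h$ returns has length $l\le2q$. An arc $S$ splits into boundedly many pieces, each of which slides vertically onto a nearby horizontal segment. Hence the number of crossings of $S$ is $l|S|+O_B((1+q|S|)^{1-\kappa})$. Comparing with $S=I$, we see that $h$ is $B'$-balanced, where $B'$ depends only on $B$, $X$ and $I$.

There are surfaces in $\cH_g$ made of one vertical cylinder~\cite{KZ}, and the lengths of their vertical saddle connections can be chosen freely. Take such a surface with circumference $1$, and a small neighbourhood $\mathcal U'\times\mathcal U''$ of it in the real and imaginary period coordinates. In this neighbourhood the core of the cylinder persists as a closed geodesic transverse to the horizontal direction. The horizontal return map to it depends only on the imaginary part. By (R1) for the horizontal direction, this map satisfies the bound in (R1) with one constant for all imaginary parts in a set $\mathcal V\subset\mathcal U''$ of positive measure.

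Throughout the neighbourhood, the horizontal return length is a bounded step function with boundedly many steps. A vertical segment of length at most $2$ splits into boundedly many pieces which slide horizontally onto arcs of the geodesic. It follows that all surfaces of area one in $\mathcal U'\times\mathcal V$ are $B$-even, for one $B$.

Change the imaginary part of our surface to a density point of $\mathcal V$ and rescale the real part to restore the area. The resulting surface $Z$ is still one vertical cylinder, of circumference close to $1$. Its image $Z^s$ under $(x,y)\mapsto(x-sy,y)$ has the same imaginary part. Therefore
\begin{equation}\label{eq:even}
\begin{gathered}
\text{for all small $s$, every neighbourhood of $Z^s$ contains}\\
\text{a set of positive measure of $B$-even surfaces.}
\end{gathered}
\end{equation}

\emph{Cylinders give towers.} Suppose that $X_q$ has a cylinder of horizontal width $a$ and holonomy $(-e,b)$, where $e/a>0$ is small and $a,b,e$ range over a compact set of positive numbers. For large $q$ the section cuts it along $h\sim qb|I|$ disjoint arcs. After removing a proportion $O(e/a)$ from each arc we obtain a tower, with any of these arcs as its base. Its class is the core of the cylinder, its twist is $(1+O(e/a)+o(1))e/a$, and its defect is $1-ab+O(e/a)+o(1)$.

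\emph{Condition (R3).} Choose $Z$ so that one vertical saddle connection occupies a proportion greater than $1-\delta/2$ of the circumference. It appears on both sides of the cylinder. The parallel segments which join corresponding points of its two copies and wind $n$ times form a second cylinder. This cylinder has area greater than $1-\delta/2$ and holonomy $(a,y_n)$, where $a$ is the width of $Z$ and $y_n\to\infty$.

Take $n$ large and $s$ slightly greater than $a/y_n$. In $Z^s$ the first cylinder gives a small positive twist. The second gives a positive twist which is as small as we like once $n$ is fixed. The second cylinder contains a closed parallelogram, of almost its full area, which runs once across the interior of the first. This configuration persists near $Z^s$. When $X_q$ is near $Z^s$ and $q$ is large, it yields a double tower of defect less than $\delta$, with $J'$ at the beginning of the parallelogram. Now apply~\eqref{eq:even}.

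\emph{Condition (R4).} Fix $Z$, and hence $B$. Given $\delta$, take a small $s>0$ and let $\mathcal B$ be the set of $B$-even surfaces in a small neighbourhood of $Z^s$. Each of them has a distinguished cylinder, whose core is a primitive class.

For a prime $p$, consider the cover of $\cH_g$ obtained by choosing a symplectic basis of homology modulo $p$. It is connected. This is clear for $g=1$, and for $g\ge2$ it holds because the differentials with simple zeros form the complement of a proper analytic subset of the Hodge bundle over Teichm\"uller space. The group $\mathrm{Sp}(2g,\Z/p)$ is transitive on non-zero vectors. So, by Proposition~\ref{pr:MV}, the cores seen at the visits of almost every forward orbit to $\mathcal B$ take all non-zero values modulo $p$. As this holds for all $p$, they generate the integer homology.

Hence, for some $L$, the surfaces $Y$ for which the cores seen at the visits $Y_q\in\mathcal B$, $1\le q\le L$, already generate form a set of positive measure. The visits of almost every orbit to this set are log-dense, which gives (R4).
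\end{proof}

\section{Smooth flows on surfaces}\label{se:smooth}
Let $M$ be a closed orientable surface of genus $g\ge2$ with a smooth area form $\omega$ of total mass one. A smooth flow preserving $\omega$ is determined by the closed form $\eta$ obtained by contracting $\omega$ with its vector field. We assume that all fixed points are simple saddles and that the flow is minimal, in the sense that every orbit other than a fixed point or a saddle connection is dense. Integrating $\eta$ over an integer basis of the homology relative to the saddles gives the \emph{relative period vector} in $\R^{4g-3}$. As usual (see~\cite{U2,FKU}), the word ``typical'' refers to Lebesgue measure on these vectors.

\begin{lm}\label{lm:smooth}
There is a set $\mathcal P_g\subset\R^{4g-3}$ of full measure with the following property. Every flow as above with relative period vector in $\mathcal P_g$ is isomorphic to a logarithmic flow over a regular translation structure on $M$ with $[dx]=\pm[\eta]$.
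\end{lm}
\begin{proof}
If the relative periods are rationally independent, a minimal flow has no saddle connection. Its measured foliation is then the vertical foliation of a translation surface with simple zeros~\cite{Ca}. Cover the stratum of such surfaces, of all areas, by countably many small product boxes in period coordinates. In each box the vertical foliation depends only on the real part. By Proposition~\ref{pr:regular} and Fubini's theorem, for almost every real part some imaginary part gives a regular surface, once $dy$ is rescaled to make the area one. Remove the exceptional real parts for all boxes and all integer bases.

It remains to check~\eqref{eq:roof} for the return time to a closed transversal. Near a saddle choose coordinates with $\eta=d(xy)$ and $\omega=V\,dx\wedge dy$. The orbit $xy=e>0$ crosses the square of side $c$ in time $\int_{e/c}^cV(x,e/x)\,dx/x$. Write $V=V(0,0)+xV_1+yV_2$ with smooth $V_1,V_2$. The constant term contributes $V(0,0)e^{-2}$ to the second derivative in $e$. The second derivative of $\int_{e/c}^cV_1(x,e/x)\,dx$ is $O(1/e)$, and the term with $V_2$ is symmetric to it. The same constant $V(0,0)$ appears in all four sectors. The time spent outside the square is smooth up to $e=0$ on each side.
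\end{proof}

\section{Results}

\subsection{New tools - the main proposition}
Until Section~\ref{se:app}, $\cT$ is a logarithmic flow over a regular surface $X$. Constants may depend on $\cT$ and $X$. The next proposition says that a time with large correlation lies very close to the height of a short integer class, and that this class alone governs the correlations at nearby times.

\begin{pr}\label{pr:main}
Let $\sigma\ll\sigma_\cT$ be a probability measure and let $\vep>0$.
\begin{itemize}
\item[(i)] For all $R>1$ and $\nu>0$ there is a finite subset of $(0,\nu]$ with the following property. If $q$ is large and $|\hat\sigma(q)|\ge\vep$, then for some $a$ in this subset and some $\Gamma\in H_1(X,\Z)$,
$$
\|\Gamma\|_q\le q^a,\qquad |\Gamma-q\xi|\le q^{1-Ra}.
$$
\item[(ii)] There is $R_0>1$ such that the following holds for each $a\in(0,\kappa/(4R_0)]$ and all large $q$. If $\Gamma\in H_1(X,\Z)$, $\|\Gamma\|_q\le q^a$ and $q/2\le v(\Gamma)\le2q$, then there is a positive measure $Q$ of mass at most $1$ on $[-q^{1-\kappa/2},q^{1-\kappa/2}]$ such that
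$$
\Big|\hat\sigma(t)-\int\hat\sigma(t-v(\Gamma)+s)\,dQ(s)\Big|\le\vep\quad\text{whenever }|t-v(\Gamma)|\le q^{1-R_0a}.
$$
\end{itemize}
\end{pr}

\begin{proof}[Outline of the proof]
We follow the pair $(p,T_tp)$. In a tower with small twist, two points with different coordinates need different times for one turn. So they slide along each other, and their contribution to the correlation averages out (Lemma~\ref{lm:align}). Applying this to both towers of a double tower, we are left with pairs for which $T_tp$ shadows $T_rp$ for a time much longer than $|r|$. Such pairs contribute $\hat\sigma(r)$ (Lemma~\ref{lm:reduce}).

By the pigeonhole principle there is a long range of scales over which the local averages of the correlation hardly change. Convexity of $f^{(k)}$ then shows that $\hat\sigma(r)$ is small unless $r$ is at the bottom of this range (Lemmas~\ref{lm:shear} and~\ref{lm:gap}). What remains are almost closed orbits, and (R2) makes their class unique.
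\end{proof}

\subsection{New tools - technical details}

\subsubsection{Birkhoff sums}
By~\eqref{eq:roof}, $f'(x)=-C_\beta/(x-\beta)+O(|x-\beta|^{-1/2})$ near $\beta$, and
\begin{equation}\label{eq:convex}
c\dist(x,\Sigma)^{-2}-C\le f''(x)\le C\dist(x,\Sigma)^{-2}.
\end{equation}

\begin{lm}\label{lm:dev}
Suppose that $0\le k=O(q)$ and that $x,\dots,T^{k-1}x$ stay $q^{-2}$ away from $\Sigma$. Let $\Gamma$ be the class of the vertical segment from $x$ to $T^kx$, closed by an arc of $I$ of length $d$. Then, for large $q$,
$$
f^{(k)}(x)=k\bar f+O(q^{1-\kappa}\log q),\quad |\Gamma-f^{(k)}(x)\xi|\le\tfrac12q^{1-\kappa/2},\quad\|\Gamma\|_q=O(1+qd).
$$
\end{lm}
\begin{proof}
By (R1) and Koksma's inequality, the $k$-th Birkhoff sum of a function $\phi$ differs from $k$ times its mean by $O(k^{1-\kappa}\operatorname{Var}\phi)$. Apply this to $f$ cut off at distance $q^{-2}$ from $\Sigma$, which has variation $O(\log q)$. Apply it also to the class of one return, closed by an arc avoiding a fixed point of $I$. This is a step function with mean $\bar f\xi$. The last bound follows by measuring the closed curve in $X_q$.
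\end{proof}

A \emph{run} in a tower is an orbit segment which visits consecutive levels without passing the top.

\begin{lm}\label{lm:tower}
Consider a tower with large $B$-balanced height. If $x,\dots,T^{k-1}x$ is a run with coordinate $z\in[\rho,1-\rho]$, then
$$
|J|\,|(f^{(k)})'(x)|\le C/\rho,\qquad|\varphi'(z)|\le C/\rho,\qquad c\le\varphi''(z)\le C/\rho^2,
$$
where $c,C>0$ depend only on $B$. Moreover, the components of $I\setminus\bigcup_{0\le j<k}T^{-j}\Sigma$ have length at most $k^{-1+o(1)}$ as $k\to\infty$.
\end{lm}
\begin{proof}
The points of the run are $|J|$-separated and lie $\rho|J|$ away from $\Sigma$, and $|J|\asymp1/h$. So the error terms in $f'$, and the points within $|J|$ of $\Sigma$, contribute $O(1/(\rho|J|))$ to $(f^{(k)})'(x)$. Let $N(s)$ be the number of points of the run in $(\beta,\beta+s)$ minus the number in $(\beta-s,\beta)$. Then $|N(s)|\le2B(1+hs)^{1-\kappa}$. Integration by parts gives $\int_{|J|}^{s_0}s^{-1}\,dN(s)=O(h)$ for any fixed small $s_0$. This proves the first two bounds.

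The upper bound on $\varphi''$ follows from~\eqref{eq:convex} and separation. Since $h$ is balanced, every orbit of length $h$ comes $C/h$-close to $\Sigma$. With~\eqref{eq:convex} this gives the lower bound. It also shows that the components for $k\ge h$ have length at most $2C/h$. The last claim follows because balanced heights are log-dense.
\end{proof}

\subsubsection{Shearing}
Let $\cD$ be the span of the functions $\int\chi(s)U_s\phi\,ds$, where $\chi\in C_c^\infty(\R)$ and $\phi$ is continuous with compact support in $\{x\notin\Sigma,\ 0<s<f(x)\}$. The space $\cD$ is dense in $L^2$ and closed under $F\mapsto F'$. By ergodicity, $\{F':F\in\cD\}$ is dense in $L_0^2$.

Given a finite list of functions $F\in\cD$, put
$$
[p,\tilde p]_w=\max_F\sup_{|s|\le w}|F(T_sp)-F(T_s\tilde p)|.
$$
Suppose that during $[-w-C,w+C]$, where $C$ depends on the list, the orbits of $p$ and $\tilde p$ cross $I$ at $\vep$-close points and at $\vep$-close times. Then, by uniform continuity, $[p,\tilde p]_w$ tends to $0$ with $\vep$, uniformly in $w$. We use this repeatedly.

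A function $\Phi$ on $I^f\times I^f$ is \emph{$w$-local} if it is bounded and Lipschitz in each variable with respect to $[\cdot,\cdot]_w$. In statements about local functions, the list, the bound and the Lipschitz constant are fixed in advance.

\begin{lm}\label{lm:shear}
There is an even function $\psi$, depending only on the flow, with $\psi(\ell)\to0$ as $\ell\to0$ and with the following property. Let $\vep,\delta>0$ and $0<|\ell|<1$. If $|r|$ is large enough, $r\ell>0$ and $\Phi$ is $|r|^{1-\vep}$-local, then
$$
\mu\{p:|\Phi(p,T_{r+\ell}p)|>2\delta\}\le\mu\{p:|\Phi(p,T_rp)|>\delta\}+\psi(\ell).
$$
\end{lm}
\begin{proof}
Exchanging the variables of $\Phi$ if necessary, assume that $r,\ell>0$. Write $p=(x,s)$ and $T_{r+\ell}p=(T^kx,s')$, so that $f^{(k)}(x)=r+\ell+s-s'$. Put $L=\ell^{-1/8}$. Discard the points with $s>L$ or $s'>L$, whose measure tends to $0$ with $\ell$. Discard also those with $k<r/(2\bar f)$, whose measure is $o(1)$ as $r\to\infty$.

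Let $J_k(x)$ be the component of $I\setminus\bigcup_{0\le j<k}T^{-j}\Sigma$ containing $x$. Its length is at most $r^{-1+o(1)}$. The function $f^{(k)}$ tends to infinity at both ends of $J_k(x)$, and by~\eqref{eq:convex} its second derivative there is at least $c|J_k(x)|^{-2}$. Let $m_k(x)$ be its minimum on $J_k(x)$.

Discard the points with $f^{(k)}(x)\le m_k(x)+\ell$. This inequality holds on a proportion $O(\sqrt\ell)$ of each component, and for our points it forces $|m_k(x)-r|\le L+1$. Since $m_{k+1}(x)\ge m_k(x)+\inf f$, the components satisfying the last condition, taken over all $k$, cover $I$ only $O(L)$ times. So we have discarded measure $O(L^2\sqrt\ell)=O(\ell^{1/4})$.

For a remaining $p$, let $x+d\in J_k(x)$ be the point on the same side of the minimum with $f^{(k)}(x+d)=f^{(k)}(x)-\ell$. Put $\pi p=p+d$. Then
$$
T_r\pi p=T_{r+\ell}p+d.
$$
Discarding measure $o(1)$, we may assume that $s<f(x+d)$ and $s'<f(T^kx+d)$. Then $\pi p$ determines $k$, so $\pi$ is injective. By convexity the map $x\mapsto x+d$ has derivative at least $1$. Hence $\pi$ does not decrease measure.

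Put $w=r^{1-\vep}$. Outside a set of measure $o(1)$, an orbit segment of length $O(w)$ stays $r^{-1+\vep/2}$ away from $\Sigma$. The integral over such segments of the sum of $1/\dist(\cdot,\Sigma)$ is $O(w\log r)$. As $|d|\le r^{-1+o(1)}$, both $[p,p+d]_w$ and $[T_{r+\ell}p,T_{r+\ell}p+d]_w$ tend to $0$ in measure. So $|\Phi(\pi p,T_r\pi p)-\Phi(p,T_{r+\ell}p)|\le\delta$ outside a further set of measure $o(1)$, and the lemma follows.
\end{proof}

\begin{wn}\label{wn:wm}
The flow $\cT$ is weakly mixing.
\end{wn}
\begin{proof}
Let $U_tG=e^{i\lambda t}G$ with $|G|=1$ and $\lambda\ne0$. Choose $\ell>0$ with $\psi(\ell)<1/2$ and $3\delta=|e^{i\lambda\ell}-1|>0$. Take $F\in\cD$ very close to $G$ in $L^2$. Then $\Phi(p,p')=F(p')-F(p)$ and large $r\in\frac{2\pi}\lambda\Z$ contradict Lemma~\ref{lm:shear}.
\end{proof}

\begin{wn}\label{wn:norigid}
Suppose that the spectral measure of $G$ has compact support in $\R\setminus\{0\}$, and let $c>0$. There is $\delta>0$ such that the following holds for every $\vep>0$ and all large $|r|$. If $Q_1,Q_2$ are positive measures of mass at most $1$ on $[-|r|^{1-\vep},|r|^{1-\vep}]$ and $\|U_{Q_1}G\|\ge c$, then
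$$
\|U_rU_{Q_1}G-U_{Q_2}G\|\ge\delta.
$$
\end{wn}
\begin{proof}
Put $G_\ell=(U_\ell-1)U_{Q_1}G/\ell$. For small $|\ell|$ we have $\|G_\ell\|\ge c'$, where $c'>0$ depends only on $c$ and $G$. The function $G_\ell$ is an average of translates of $G'\in L^2$, so the functions $|G_\ell|^2$ are uniformly integrable. Hence $\mu\{|G_\ell|>c'/2\}\ge b$ for some $b>0$ independent of $\ell$ and $Q_1$. Fix $\ell$ of the same sign as $r$ with $\psi(\ell)<b/2$, and put $\delta_1=c'|\ell|/8$.

Suppose that the conclusion fails for $\delta$. Take $F\in\cD$ with $\|F-G\|<\delta$, and let $\Phi(p,p')=U_{Q_1}F(p')-U_{Q_2}F(p)$. Both $\Phi(p,T_rp)$ and $\Phi(p,T_{r+\ell}p)-\ell\,G_\ell(T_rp)$ have $L^2$ norm at most $3\delta$. Lemma~\ref{lm:shear} with threshold $\delta_1$ gives $b-9\delta^2/\delta_1^2\le9\delta^2/\delta_1^2+b/2$. This is false for small $\delta$.
\end{proof}

\subsubsection{Pairs of points in a tower}
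Fix $F\in\cD$ with zero mean. For $t\in\R$ write $p'=T_tp$ and $H(p)=F(p')\overline{F(p)}$. If $p$ and $p'$ both lie above a given tower, let $z,z'$ be their coordinates and put $\theta=z'-z$.

\begin{lm}\label{lm:align}
Let $B,\vep>0$ and let $\tau_0$ be small enough. Consider a tower with twist $\tau\in[\tau_0,2\tau_0]$ and with sufficiently large $B$-balanced height $h$. Let $S\subset I^f$ be a set whose indicator is constant on $\{T_sp:0\le s\le h\tau^{-2/3}\}$ for all $p$ outside a set of measure $\tau^{1/4}$. Then, for every $t$,
$$
\Big|\int_{S\cap\{|\theta|>\sqrt\tau\}}H\,d\mu\Big|<\vep.
$$
\end{lm}
\begin{proof}
Since $f$ is integrable, we can fix $\rho$ so that the pairs with $z$ or $z'$ outside $[\rho,1-\rho]$ contribute less than $\vep/4$. Below, constants depend on $B$, $\rho$ and $F$, and $o(1)$ refers to $h\to\infty$ with $\tau_0$ fixed.

\emph{Step 1. Turning around the tower.} Let $p=(x,s)$ and $p'=(x',s')$ have coordinates in $[\rho/2,1-\rho/2]$, and let $|k|\tau\le\rho/8$. Put $W^kp=p+k\tau|J|=T_{f^{(kh)}(x)}p$. Then
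\begin{equation}\label{eq:turn}
T_tW^kp=T_{\ell_k}W^kp',\qquad\ell_k=f^{(kh)}(x)-f^{(kh)}(x').
\end{equation}
If $x=T^ix_0$ with $x_0\in J$ and $0\le i<h$, then $f^{(kh)}(x)-f^{(kh)}(x_0)=f^{(i)}(x_0+k\tau|J|)-f^{(i)}(x_0)$. This is $O(|k|\tau)$ by Lemma~\ref{lm:tower}. For $k\geq0$ we have $f^{(kh)}(x_0)=\sum_{0\le j<k}\varphi(z+j\tau)$, and similarly for $k<0$. As $\varphi''$ is bounded,
\begin{equation}\label{eq:lag}
\ell_k=-k\Delta+O(|k|\tau+k^2\tau|\theta|),\qquad\Delta=\varphi(z')-\varphi(z).
\end{equation}
In particular $\ell_k$ is bounded independently of $h$. So, outside a set of measure $o(1)$, the map $W^k$ preserves $\mu$ and replaces $(z,z')$ by $(z+k\tau,z'+k\tau)$.

\emph{Step 2. The lag $\Delta$ is usually comparable to $\theta$.} For fixed $\theta\ne0$, the quotient $\Delta/\theta=\int_0^1\varphi'(z+s\theta)\,ds$ has derivative at least $c$ in $z$. Let $\nu$ be small. Among the points $W^kp$ with $0\le k<\sqrt\nu/\tau$, at most $2\nu/(c\tau)+1$ satisfy $|\Delta|<\nu|\theta|$. Averaging over $k$ shows that the pairs with coordinates in $[\rho,1-\rho]$ and $|\Delta|<\nu|\theta|$ have measure $O(\sqrt\nu+\tau/\sqrt\nu)+o(1)$. Fix $\nu$ so that, for small $\tau_0$, this measure times $\|F\|_\infty^2$ is less than $\vep/4$.

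\emph{Step 3. Averaging.} Let $L$ be a large integer. Divide the set
$$
S\cap\{z,z'\in[\rho,1-\rho],\ |\theta|>\sqrt\tau\}
$$
into $O(\log(1/\tau))$ parts $S_n$ on which $2^{-n-1}<|\theta|\le2^{-n}$. On $S_n$ put $K=L2^n\le L/\sqrt\tau$. For $0\le k<K$, the map $W^k$ moves a point along its orbit by time $O(Kh)\le h\tau^{-2/3}$, by Lemma~\ref{lm:dev}. By Step 1 and the assumption on $S$, it preserves $S_n$ up to measure $O(\tau^{1/4}+L\sqrt\tau)+o(1)$. By~\eqref{eq:turn} and~\eqref{eq:lag},
$$
H(W^kp)=F(T_{-k\Delta}p')\overline{F(p)}+O(L^2\sqrt\tau)+o(1)
$$
on $S_n$, outside a set of measure $o(1)$. Average over $k$ and sum over $n$. Up to an error which tends to $0$ as $h\to\infty$ and then $\tau_0\to0$, the modulus of $\int_{\bigcup S_n}H\,d\mu$ is at most
$$
\|F\|_\infty\int|\Psi_{z,z'}(p')|\,d\mu(p),\qquad\Psi_{z,z'}=\frac1K\sum_{0\le k<K}U_{-k\Delta}F.
$$
Here we integrate over all pairs with $z,z'\in[\rho,1-\rho]$ and $|\theta|>\sqrt\tau$.

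For fixed $\tau_0$ and $L$ the functions $\Psi_{z,z'}$ lie in a compact set for the uniform norm. The pair $(z,z')$ is constant on orbit segments of any fixed length, outside a set of measure $o(1)$. By the mean ergodic theorem we may therefore replace $|\Psi_{z,z'}(p')|$ by $\|\Psi_{z,z'}\|_1$, with error $o(1)$.

Apart from the pairs of Step 2, we have $0<|\Delta|\le C$ and $K|\Delta|\ge L\nu/2$. The multiplier $K^{-1}\sum_ke^{-ik\Delta\lambda}$ is then $O((L\nu)^{-1/2})$ outside the $(L\nu)^{-1/2}$-neighbourhood of $\frac{2\pi}\Delta\Z$. This lattice has spacing at least $2\pi/C$, and the spectral measure of $F$ is continuous by Corollary~\ref{wn:wm}. Hence $\|\Psi_{z,z'}\|_2\to0$ uniformly as $L\to\infty$. Choose $L$, then $\tau_0$, then $h$.
\end{proof}

\subsubsection{Reduction to shorter times}
We say that $p$ has \emph{offset} $(r,d)$ at time $t$ if
$$
T_rp=T_tp+d.
$$
Consider a double tower. For $y\in J'$ whose coordinate in the second tower lies in $[\tau,1-\tau]$, the \emph{passage} of $y$ is the orbit segment $\{T_s(y,0):0\le s<f^{(mh)}(y)\}$. Passages are disjoint, and their durations are comparable to $h/\tau$ by~\eqref{eq:sizes} and Lemma~\ref{lm:dev}. Let $\E_y$ denote the time average over the passage of $y$. The passage is \emph{matched}, with \emph{delay} $r$, if
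$$
T_{t-r}(y,0)=(y',0),\qquad|r|\le h\tau^{-2/3},\qquad|y-y'|\le\sqrt{\tau'}\,|J'|.
$$
In our towers $\sqrt{\tau'}$ will be much smaller than $\tau$, so $y'\in J'$. Visits to $J'$ are at least $ch/\tau$ apart, so the delay is unique. Let $\cM$ be the union of the matched passages.

\begin{lm}\label{lm:reduce}
For every $\vep>0$ there is a family of double towers, with log-dense heights and with twists bounded below, such that the following holds for each of them and every $t$.
\begin{itemize}
\item[(i)] On a matched passage with delay $r$, all points but a proportion $\vep$ have an offset $(r(p),y-y')$ with $|r(p)-r|<\vep$. Moreover, for every $h$-local $\Phi$,
$$
\Big|\E_y\Phi(p,T_tp)-\int\Phi(p,T_rp)\,d\mu(p)\Big|<\vep.
$$
\item[(ii)] $|\int_{I^f\setminus\cM}H\,d\mu|<\vep$.
\item[(iii)] Apart from a set of measure $\vep$, each point having an offset $(r_1,d)$ with $|r_1|\le h$ and $|d|\le1/(h\log h)$ lies on a matched passage whose delay differs from $r_1$ by at most $1$.
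\end{itemize}
\end{lm}
\begin{proof}
We use the towers of (R3). Call a quantity \emph{negligible} if it becomes arbitrarily small, uniformly in $t$, when we choose $\delta$ small, then $\tau_0$ small, then $\tau_0'$ small and finally $h$ large. The measure of the complement of the passages is negligible.

(i) Lemma~\ref{lm:tower} for the second tower gives
\begin{equation}\label{eq:close}
|f^{(n)}(y)-f^{(n)}(y')|\le C(B,\tau_0)\sqrt{\tau'},\qquad0\le n\le mh.
\end{equation}
Let $p=T_s(y,0)$ be at time distance at least $2h\tau^{-2/3}$ from the ends of the passage. This excludes a proportion $O(\tau^{1/3})$ of it. Then $T_tp=T_{s+r}(y',0)$ lies above some $T^ny'$ with $0\le n<mh$. So $p$ has offset $(r+f^{(n)}(y)-f^{(n)}(y'),y-y')$, and $[T_tp,T_rp]_h$ is negligible. It remains to compare $\E_y\Psi$ with $\int\Psi\,d\mu$ for $\Psi(p)=\Phi(p,T_rp)$.

Let $\tilde y$ be the starting point of any other passage, and pair $p=(T^ny,s)$ with $\tilde p=(T^n\tilde y,s)$. The unpaired time is $\sum_n|f(T^ny)-f(T^n\tilde y)|=O(\log h)$. Apart from a proportion $O(\tau^{1/4})$, the paired points have coordinates in $[\tau^{1/4},1-\tau^{1/4}]$ in the first tower. During time $2h\tau^{-2/3}$ in either direction they make $O(\tau^{-2/3})$ runs, and their coordinates move by $O(\tau^{1/3})$. Since $|y-\tilde y|\le\tau|J|$, Lemma~\ref{lm:tower} shows that their crossing times differ by $O(\tau\cdot\tau^{-2/3}\cdot\tau^{-1/4})=O(\tau^{1/12})$. So $\Psi(p)-\Psi(\tilde p)$ is negligible. Thus $\Psi$ has almost the same average on all passages, and this average is almost $\int\Psi\,d\mu$.

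(ii) Let $\theta$ and $\theta'$ be the differences of coordinates of $p'$ and $p$ in the first and the second tower. Suppose that $p$ lies on a passage, above level $jh+i$ of the second tower, and that $p'$ lies above level $j'h+i'<mh$, where $0\le i,i'<h$. This holds outside a negligible set. Then $\theta=(j'-j)\tau+\theta'|J'|/|J|$. If $|\theta|\le\sqrt\tau$ and $|\theta'|\le\sqrt{\tau'}$, then $|j-j'|\le\tau^{-1/2}+1$, and the passage is matched by Lemma~\ref{lm:dev}. Conversely, by the proof of (i), $|\theta'|\le\sqrt{\tau'}$ on all but a negligible part of $\cM$. So, up to a negligible set, $I^f\setminus\cM$ is the disjoint union of
$$
\{|\theta'|>\sqrt{\tau'}\}\quad\text{and}\quad S\cap\{|\theta|>\sqrt\tau\},\qquad\text{where }S=\{|\theta'|\le\sqrt{\tau'}\}\setminus\cM.
$$
For the first set use Lemma~\ref{lm:align} in the second tower, and for the other use it in the first tower. To check its assumption, note that the indicator of $S$ changes along an orbit only when $p$ or $p'$ crosses $J'$, $T^{mh}J'$ or $T^{h'}J'$. Within time $h\tau^{-2/3}$ this happens on a set of measure at most $6|J'|h\tau^{-2/3}=O(\tau^{1/3})$.

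(iii) Write $T_tp=(x',s')$. Outside a negligible set, $s'\le h$ and $p$ lies on the passage of some $y$, at time distance more than $2h$ from its ends. Then $(x'+d,0)=T_{r_1-s'}p=(T^ny,0)$ for some $0\le n<mh$. Put $y'=y-d$. As $d=o(|J'|)$, we have $x'=T^ny'$. Hence the passage is matched with delay $r_1+f^{(n)}(y')-f^{(n)}(y)$, and~\eqref{eq:close} applies.
\end{proof}

\subsubsection{A gap between the scales}

\begin{lm}\label{lm:gap}
Let $G\in L^2_0$, $c(t)=\langle U_tG,G\rangle$ and $\vep>0$. There is $N$ such that, for any $0<a_0<a_1<\dots<a_{3N}<1$, all large $q$ and all $t$, there are an index $0\le i<N$ and a set $E_t\subset I^f$ with the following properties.
\begin{itemize}
\item[(a)] Each $p\in E_t$ has an offset $(r(p),d(p))$ with $|r(p)|\le2q^{1-a_{3i+2}}$ and $|d(p)|\le q^{2a_{3i+1}-1}$.
\item[(b)] $|c(t)-\int_{E_t}c(r(p))\,d\mu(p)|<\vep$.
\item[(c)] Apart from a set of measure $\vep$, the set $E_t$ contains all points having an offset $(r,d)$ with $|r|\le2q^{1-a_{3N}}$ and $|d|\le q^{a_0-1}$.
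\end{itemize}
\end{lm}
\begin{proof}
A small change of $G$ changes $c$ uniformly little. So we may assume that $G=F=F_0'$ with $F_0\in\cD$, and it is enough to obtain errors $O(\vep)$ with constants depending on $F_0$. Choose $0<\ell<\vep$ with $\psi(\ell)<\vep$, and put $\delta=\vep\ell$.

Let $w_i=q^{1-a_{3i}}$ and $H_0=U_tF_0\cdot\overline F$. The operator $\cA_{w_i}-\cA_{w_{i+1}}$ has spectral multiplier $O(\min(1,w_i|\lambda|,(w_{i+1}|\lambda|)^{-1}))$. Since $w_i\ge2w_{i+1}$, the squares of these multipliers have a sum bounded by an absolute constant. Hence, if $N$ is large in terms of $\vep$ and $F_0$, some $i<N$ satisfies
\begin{equation}\label{eq:energy}
\|\cA_{w_i}H_0-\cA_{w_{i+1}}H_0\|_2\le\vep\delta^2/4.
\end{equation}
Apply Lemma~\ref{lm:reduce} with precision $\delta^2/4$, and take a double tower of height $h=q^{1-a_{3i+1}+o(1)}$. Put $w=w_{i+1}\le h$ and
$$
\Phi(p,p')=\frac1w\int_0^wF_0(T_sp')\overline{F(T_sp)}\,ds.
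$$
This function is $w$-local, and $\Phi(p,T_tp)=\cA_wH_0(p)$.

Passages have duration $o(w_i)$. So on each passage $\cA_{w_i}H_0$ equals a constant $b$ up to $o(1)$. By~\eqref{eq:energy}, $\E_y|\Phi(p,T_tp)-b|\le\delta^2/2$ except on passages of total measure at most $\vep$. For every other matched passage, with delay $r$, Lemma~\ref{lm:reduce}(i) gives
$$
\int|\Phi(p,T_rp)-b|\,d\mu(p)\le\delta^2.
$$

Suppose in addition that $|r|>q^{1-a_{3i+2}}$, and give $\ell$ the sign of $r$. Lemma~\ref{lm:shear} applies to $\Phi-b$. It shows that
$$
\big(\Phi(p,T_{r+\ell}p)-\Phi(p,T_rp)\big)/\ell
$$
has modulus at most $3\delta/|\ell|=3\vep$ outside a set of measure $2\delta+\psi(\ell)$. This quotient is bounded by $\|F\|_\infty^2$ everywhere. Its integral is $\ell^{-1}\int_0^\ell c(r+s)\,ds=c(r)+O(|\ell|)$. Therefore $c(r)=O(\vep)$.

By Lemma~\ref{lm:reduce}(i) and (ii), $c(t)=\int H\,d\mu$ is within $O(\vep)$ of the integral over $\cM$ of $c$ evaluated at the delay. We have just seen that the delays with $|r|>q^{1-a_{3i+2}}$ contribute $O(\vep)$. Let $E_t$ consist of the points of the remaining matched passages which have the offset given by Lemma~\ref{lm:reduce}(i). Then (a) holds since $|J'|=O(1/h)$, and (b) holds since $c$ is Lipschitz. Finally (c) follows from Lemma~\ref{lm:reduce}(iii).
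\end{proof}

\subsubsection{Proof of the main technical result}
\begin{proof}[Proof of Proposition~\ref{pr:main}]
Apply Lemma~\ref{lm:gap} to a function with spectral measure $\sigma$, with $\vep/3$ in place of $\vep$. We take $a_j=a_0b^j$, where $b\geq4$ is chosen below and $a_{3N}\le\kappa/4$. Let $q/3\le t\le3q$.

Let $p\in E_t$ have offset $(r,d)$, and write $T_tp=(x',s')$. Then $T_{t-r}(x'+d,0)=(x',0)$. So $x'+d=T^{-k}x'$ and $t-r=f^{(k)}(T^{-k}x')$ for some $0<k\le Cq$. Let $\Gamma(p)$ be the class of this orbit segment, closed by the short arc. Remove from $E_t$ the set, of measure $o(1)$, on which the backward orbit of $x'$ of length $Cq$ comes $q^{-2}$-close to $\Sigma$. By Lemma~\ref{lm:dev},
\begin{equation}\label{eq:class}
\|\Gamma(p)\|_q\le q^{3a_{3i+1}},\qquad|\Gamma(p)-t\xi|=O(q^{1-ba_{3i+1}}).
\end{equation}

(i) Take $t=q$, $b=4R$, and $a_0$ so small that also $a_{3N}\le\nu$. Since $|\hat\sigma(q)|\ge\vep$, property (b) shows that $E_t$ is non-empty. So~\eqref{eq:class} gives the claim with $a=3a_{3i+1}$.

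(ii) Take $b=6g+4$, $R_0=b^{3N}$ and $a_0=a$. For $p\in E_t$ we have
$$
\|\Gamma(p)-\Gamma\|_q\le2q^{3a_{3i+1}},\qquad|v(\Gamma(p)-\Gamma)|=O(q^{1-(6g+4)a_{3i+1}}).
$$
By (R2), $\Gamma(p)=\Gamma$. In particular $k=|\langle\Gamma,I\rangle|$ does not depend on $p$ or $t$.

For this $k$, let $E$ be the set of points $(x',s')$ such that the orbit segment from $T^{-k}x'$ to $x'$ stays $q^{-2}$ away from $\Sigma$ and, closed by the short arc, has class $\Gamma$. If $E$ is non-empty, then $k=O(q)$ because $v(\Gamma)\le2q$. The closing arc has length $|u(\Gamma)|\le q^{a-1}$. Let $Q$ be the image of $\mu|_E$ under
$$
(x',s')\mapsto v(\Gamma)-f^{(k)}(T^{-k}x').
$$
It does not depend on $t$, and by Lemma~\ref{lm:dev} it has the required support.

Each point of $T_{-t}E$ has an offset with $r=t-f^{(k)}(T^{-k}x')$, so that $|r|\le2q^{1-a_{3N}}$, and with $|d|\le q^{a-1}$. We have shown that $E_t\subset T_{-t}E$ and that $r(p)$ equals this $r$ on $E_t$. By (c), the difference of the two sets has measure at most $\vep/3+o(1)$. Now (b) gives the claim.
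\end{proof}

\subsection{Application}\label{se:app}
We can now state the main result.

\begin{tw}\label{tw:main}
Let $\cT$ and $\cS$ be logarithmic flows over regular surfaces $X$ and $Y$, of arbitrary genera. If they are not spectrally disjoint, then there is an isomorphism $A\colon H_1(X,\Z)\to H_1(Y,\Z)$ which preserves the intersection form up to sign and satisfies $A\xi_X=\xi_Y$. In particular $X$ and $Y$ have the same genus and $\Lambda(X)=\Lambda(Y)$.
\end{tw}

Every such isomorphism, and also its negative, is induced by a diffeomorphism. So Lemma~\ref{lm:smooth} gives the following.

\begin{wn}\label{wn:smooth}
Consider two minimal area-preserving flows with simple saddles, given by forms $\eta$ and $\eta'$ on surfaces $M$ and $M'$ of area one and genera $g,g'\ge2$. Suppose that their relative period vectors lie in $\mathcal P_g$ and $\mathcal P_{g'}$. Then either the flows are spectrally disjoint, or some diffeomorphism $M\to M'$ pulls $[\eta']\in H^1(M',\R)$ back to $[\eta]\in H^1(M,\R)$.
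\end{wn}

\begin{wn}
Let $\cT$ be a logarithmic flow over a regular surface, for instance a typical minimal area-preserving flow with simple saddles. If $c,c'$ are non-zero real numbers with $|c|\ne|c'|$, then $(T_{ct})$ and $(T_{c't})$ are spectrally disjoint. In particular $\cT$ has singular spectrum.
\end{wn}
\begin{proof}
Spectral types of flows are symmetric, so assume that $c,c'>0$. The flow $(T_{ct})$ is a logarithmic flow over $X_c$, whose asymptotic cycle is $c\xi$. If $A(c\xi)=c'\xi$ with $A$ invertible over $\Z$, then (R5) gives $c=c'$. If $\sigma_\cT$ had an absolutely continuous part, it would not be singular to its dilations by factors close to $1$.
\end{proof}

For $g=1$ the base is a rotation and $\Sigma$ is a single point $\beta$. By~\eqref{eq:roof}, $f(x)+C_\beta\log|x-\beta|$ has one-sided limits at $\beta$. Put $C=C_\beta$, and let $j$ be the left limit minus the right one.

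\begin{tw}\label{tw:torus}
Let $\cT$ and $\cS$ be logarithmic flows over regular tori. If they have the same triple $(\Lambda,C,|j|)$, then $\cS$ is isomorphic to $(T_t)$ or to $(T_{-t})$. Otherwise they are spectrally disjoint.
\end{tw}

\begin{uw}
Consider the roofs $-\ln x-\ln(1-x)-2+f_1+c$ of~\cite{KP}, with $f_1$ of class $C^2$ on the circle and of zero mean. Over the rotation by $\alpha$ they have $C=1$, $j=0$ and $\Lambda=c^{-1}(\Z+\alpha\Z)$. Theorem~\ref{tw:torus} classifies these flows for $\alpha$ in a set of full measure. The very well approximable numbers treated in~\cite{KP} lie outside this set.
\end{uw}

\subsubsection{Limit distributions}

\begin{lm}\label{lm:limit}
Let $\cT$ be a logarithmic flow over a regular surface, let $\sigma\ll\sigma_\cT$ be a probability measure and let $B>0$. There is $\delta>0$ such that every tower with $B$-balanced height greater than $1/\delta$, and with defect and twist less than $\delta$, admits a time $q$ with
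$$
|q-\varphi(1/2)|\le1/\delta,\qquad|\hat\sigma(q)|\ge\delta.
$$
\end{lm}
\begin{proof}
Otherwise there is a sequence of towers with $B$-balanced heights tending to infinity, and with defects and twists tending to $0$, such that $\hat\sigma(\varphi(1/2)+s)\to0$ for every $s$. By Lemma~\ref{lm:tower} we may assume that $\varphi(1/2)-\varphi$ converges locally uniformly on $(0,1)$ to a function $\chi$ with $|\chi(z)|\le C\log\frac1{z(1-z)}$. The distribution $P$ of $\chi$ has exponential tails, so $\hat P$ is analytic on $\R$.

If $p=(x,s)$ has coordinate $z$ in a compact subset of $(0,1)$, then $f^{(h)}(x)=\varphi(z)+O(\tau)$, as in the proof of Lemma~\ref{lm:align}. Thus $T_{\varphi(1/2)}p=T_{\chi(z)+o(1)}(p+\tau|J|)$. The coordinate $z$ is asymptotically uniformly distributed, by Lemma~\ref{lm:dev}, and it is constant on long orbit segments. The mean ergodic theorem gives $U_{\varphi(1/2)}\to U_P$ weakly, first on $\cD$ and then on $L^2$. Hence $\int e^{is\lambda}\hat P(\lambda)\,d\sigma(\lambda)=0$ for all $s$, and $\hat P=0$ almost everywhere for $\sigma$. This is impossible, because $\sigma$ is continuous and the zeros of $\hat P$ are isolated.
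\end{proof}

\subsubsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{tw:main}]
Take a probability measure $\sigma$, with compact support in $\R\setminus\{0\}$, which is absolutely continuous with respect to both $\sigma_\cT$ and $\sigma_\cS$. We use the smaller of the two exponents $\kappa$. Take $B$ from (R4) for $X$, and $\delta$ from Lemma~\ref{lm:limit}. Call the towers of $\cT$ described in that lemma \emph{good}. By Lemma~\ref{lm:dev}, the time $q$ and the class $\gamma$ of a high good tower satisfy
\begin{equation}\label{eq:good}
|\hat\sigma(q)|\ge\delta,\qquad q\asymp h,\qquad\|\gamma\|_q=O(1),\qquad|\gamma-q\xi_X|\le q^{1-\kappa/2}.
\end{equation}

\emph{Step 1. For every $\nu>0$ and every sufficiently high good tower there is $\Gamma\in H_1(Y,\Z)$ with}
\begin{equation}\label{eq:partner}
\|\Gamma\|_q\le q^\nu,\qquad|\Gamma-q\xi_Y|=o(q),\qquad|v(\Gamma)-v(\gamma)|\le q^{1-\kappa/4}.
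\end{equation}
The point is that the last exponent does not depend on $\nu$.

Let $G$ be a function with spectral measure $\sigma$ for $\cS$. Let $\delta_1$ be given by Corollary~\ref{wn:norigid} for $c=\delta/2$, and fix $\vep<\min(\delta/2,\delta_1^2/4)$. Take $R_0$ as in Proposition~\ref{pr:main}(ii), valid for both flows. We may assume that $\nu\le\kappa/(8R_0)$. Proposition~\ref{pr:main}(i) for $\cS$, with $R=3R_0$, gives a number $a\le\nu$ from a fixed finite set and a class $\Gamma$ with $\|\Gamma\|_q\le q^a$ and $|\Gamma-q\xi_Y|\le q^{1-3R_0a}$.

Apply Proposition~\ref{pr:main}(ii) to $\gamma$ in $X$ and to $\Gamma$ in $Y$. This gives measures $Q_X$ and $Q_Y$. Put
$$
m_X(\lambda)=e^{-i\lambda v(\gamma)}\hat Q_X(\lambda),\qquad m_Y(\lambda)=e^{-i\lambda v(\Gamma)}\hat Q_Y(\lambda).
$$
For $|t-q|\le q^{1-2R_0a}$, both $\int e^{it\lambda}m_X\,d\sigma$ and $\int e^{it\lambda}m_Y\,d\sigma$ are within $\vep$ of $\hat\sigma(t)$. The functions $\overline{m_X}$ and $\overline{m_Y}$ are themselves averages, of mass at most $1$, of characters $e^{it\lambda}$ with $t$ in this range. Hence
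$$
\|m_X-m_Y\|_{L^2(\sigma)}^2\le4\vep<\delta_1^2.
$$
Taking $t=q$ also gives $\|m_Y\|_{L^2(\sigma)}\ge\delta/2$. With $r=v(\gamma)-v(\Gamma)$, these inequalities say that
$$
\|U_rU_{Q_Y}G-U_{Q_X}G\|<\delta_1,\qquad\|U_{Q_Y}G\|\ge\delta/2.
$$
If $|r|>q^{1-\kappa/4}$, both measures are supported in $[-|r|^{1-\kappa/4},|r|^{1-\kappa/4}]$, which contradicts Corollary~\ref{wn:norigid}. This proves~\eqref{eq:partner}.

\emph{Step 2. The correspondence $\gamma\mapsto\Gamma$ is linear.} Below, $C$ depends only on the two genera. Fix $\nu$ small in terms of $\kappa$ and the genera, and choose $\Gamma$ for every high good tower. Now let $q$ be any large number, and let $\cG_q$ be the set of good towers with height in $[q,q^{1+3\nu}]$. For these towers,
$$
\|\gamma\|_q\le q^{C\nu},\qquad\|\Gamma\|_q\le q^{C\nu},\qquad|v(\Gamma)-v(\gamma)|\le q^{1-\kappa/4+C\nu}.
$$
By (R4), some of their classes $\gamma_1,\dots,\gamma_{2g}$ form a basis of $H_1(X,\Q)$. By (R2) and Cramer's rule, the class $\gamma_0$ of any tower in $\cG_q$ satisfies a relation $\sum_{i=0}^{2g}n_i\gamma_i=0$ with integers $|n_i|\le q^{C\nu}$ and $n_0\ne0$. The class $\Gamma_*=\sum n_i\Gamma_i$ then satisfies
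$$
\|\Gamma_*\|_q\le q^{C\nu},\qquad|v(\Gamma_*)|\le q^{1-\kappa/4+C\nu}.
$$
Since $\nu$ is small, (R2) for $Y$ forces $\Gamma_*=0$. So there is a rational linear map $A_q$ with $A_q\gamma=\Gamma$ for all towers in $\cG_q$.

If $q\le q'\le q^{1+\nu}$, then by (R4) the classes of the towers in $\cG_q\cap\cG_{q'}$ generate $H_1(X,\Z)$. Hence $A_q=A$ does not depend on large $q$, and $A$ maps $H_1(X,\Z)$ into $H_1(Y,\Z)$. Divide $A\gamma=\Gamma$ by the time of the tower and pass to the limit. By~\eqref{eq:good} and~\eqref{eq:partner}, $A\xi_X=\xi_Y$.

\emph{Step 3. The map $A$ is an isomorphism preserving the intersection form up to sign.} Exchanging the two flows gives an integer map $A'$ with $A'\xi_Y=\xi_X$. By (R5), both $A'A$ and $AA'$ are the identity. So $A$ is an isomorphism, and $\Lambda(X)=\Lambda(Y)$.

Define a rational matrix $D$ by $\langle A\alpha,A\alpha'\rangle=\langle D\alpha,\alpha'\rangle$. Then $\det D=1$. For the basis of Step 2,
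$$
|\langle D\xi_X,\gamma_i\rangle|=|\langle\xi_Y,\Gamma_i\rangle|=|u(\Gamma_i)|\le q^{C\nu-1}.
$$
The integer matrix $(\langle\gamma_i,\gamma_j\rangle)$ is non-singular, and its entries are at most $q^{C\nu}$ by (R2). So the coordinates of $D\xi_X$ in the basis $(\gamma_i)$ are at most $q^{C\nu-1}$. By~\eqref{eq:good}, the distance from $D\xi_X$ to $\R\xi_X$ is at most $q^{C\nu-\kappa/2}$, which tends to $0$. By (R5), $D$ is scalar, and so $D=\pm\mathrm{Id}$.
\end{proof}

\subsubsection{Flows over rotations}
\begin{proof}[Proof of Theorem~\ref{tw:torus}]
By Theorem~\ref{tw:main} we may assume that $\Lambda(X)=\Lambda(Y)=\Lambda$.

\emph{A common base.} The length of the section of $\cS$ and the angle of its rotation form a basis of $\Lambda$. So $X$ has a closed geodesic of the same transverse length, whose return map is the rotation by the same angle up to sign.

Represent $\cT$ as a time change of the vertical flow on $X$, as follows. Let the time density be a small constant, and add the remaining part of $f$ by means of a smooth vertical bump function in a thin collar of the original section. The density is singular only on a short vertical segment, and we translate the geodesic so that it misses this segment. The return time to the geodesic then satisfies~\eqref{eq:roof} at one point, with the same $C$ and $j$.

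Reflecting the circle only changes the sign of $j$. After rescaling the circle, we may therefore assume that both flows are special flows over the same rotation by $\alpha$ on $\R/\Z$, under roofs which are singular at $0$ and have the same mean $\bar f$. Each roof has the form
$$
\bar f+\phi_{C,j}+f_1,\qquad\phi_{C,j}(x)=-C\log(2\sin\pi x)+j(x-\tfrac12),\quad0<x<1,
$$
where $f_1$ is continuous on the circle, has zero mean and satisfies $f_1''(x)=O(1/\|x\|)$. Thus $\hat f_1(n)=O(n^{-2}\log|n|)$. By (R2), non-zero integer classes satisfy $\|\gamma\|_q\ge q^{-o(1)}$. On a torus this gives $\|n\alpha\|\ge|n|^{-1-o(1)}$. Hence $f_1$ is a coboundary with transfer function in $L^2$.

\emph{Equal invariants.} If $C$ and $j$ agree, the roofs are cohomologous and the flows are isomorphic. The map $(x,s)\mapsto(-x,f(x)-s)$ conjugates the reversed flow to the special flow under $f(-x)$, which replaces $j$ by $-j$. This proves the first assertion.

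\emph{Different invariants.} By (R4) there are reduced fractions $p/h$ with $h\to\infty$ and $\tau=h|h\alpha-p|\to0$. Let $\phi=\phi_{C,j}$. We claim that $\phi^{(h)}(x)-\phi(hx)\to0$ in $L^2$. We have $\hat\phi(n)=O(1/|n|)$ and $h\hat\phi(lh)=\hat\phi(l)$. The Fourier coefficients of $\phi^{(h)}$ are $\hat\phi(n)K_n$, where $K_n=\sum_{0\le k<h}e^{2\pi ikn\alpha}$.
\begin{itemize}
\item If $|n|\le h/\sqrt\tau$ and $h\mid n$, then $K_n=h(1+O(\sqrt\tau))$.
\item If $|n|\le h/\sqrt\tau$ and $h\nmid n$, then $|K_n|\le C|n|\tau/(h\|np/h\|)$. These $n$ contribute $O(\tau^{3/2})$ to the squared norm.
\item The sum of $|K_n|^2$ over any $h$ consecutive integers is $O(h^2)$. So the $n$ with $|n|>h/\sqrt\tau$ contribute $O(\sqrt\tau)$.
\end{itemize}
This proves the claim. Also $f_1^{(h)}\to0$ in $L^2$.

By Proposition~\ref{pr:FL}, $U_{h\bar f}\to\int U_{-s}\,dP_{C,j}(s)$, where $P_{C,j}$ is the distribution of $\phi_{C,j}$. The times are the same for both flows. If the flows are not spectrally disjoint, the Fourier transforms of the two distributions agree on an uncountable set. They are analytic, so the distributions are equal. Since
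$$
P_{C,j}((s,\infty))\sim\frac1\pi\cosh\Big(\frac j{2C}\Big)e^{-s/C}\quad\text{as }s\to\infty,
$$
the two flows have the same $C$ and the same $|j|$.
\end{proof}

\end{document}
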